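# Suffix Trees in Worst-Case Constant Time per Letter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Online suffix tree construction asks for a data structure that keeps the suffix tree of a text while letters arrive. Over a constant alphabet, constant amortized time per letter has been known since 1973, and the best published worst-case bound is $O(\log\log n)$. We give a deterministic linear-space structure that takes each letter in worst-case constant time. After every letter, the exact current tree can be explored from its root in constant time per edge. The tree is held as two overlaid tries, one of them for the $O(\log^5 n)$ newest leaves. The main step is to add any $m$ letters to an explicit suffix tree in $O(m+\log^5 n)$ worst-case time. The method comes from a recent order-maintenance algorithm: outdated parts stay in service while fresh ones are filled, growth pays for the repairs, and a constant-time guard separates correctness from timing. We also compute the LZ77 factorization online in worst-case constant time per letter, with no delay.

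## 1 Introduction

The *real-time suffix tree problem* asks to maintain the suffix tree of a growing text with a constant amount of work per letter. As usual, the text grows at the end where a letter adds just one suffix. Weiner's algorithm [25] then inserts one leaf per letter. It climbs from the previous leaf to a node with a suitable *link*, follows the link, and repairs the links that the insertion has made wrong. Both the climb and the repair take constant time on average, and both can take linear time for one letter.

Amir et al. [1] gave a worst-case bound of $O(\log n)$ per letter, and Breslauer and Italiano [6] lowered it to $O(\log\log n)$ for constant alphabets. Later work treated larger alphabets [13, 16, 19] without improving this bound. It is also the best bound we know of for online LZ77 factorization [17]. Kucherov and Nekrich [19] list real-time construction of the tree as open. Their real-time indexes [19, 20] find patterns without maintaining the full tree.

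Faster individual searches do not seem to be enough. A text can force a long run of consecutive letters that each need a long climb, and then even a small overhead per letter accumulates into a large backlog.

We approach this with the method of Firsov's order-maintenance structure [12], whose splitting scheme descends from Dietz and Sleator [10]. There, an outdated unit keeps answering queries while its members drain into fresh units. The insertions that enlarge a unit pay for its drain. A guard checks each write and has a slow fallback, so correctness does not wait for the timing analysis. Guards are especially useful here, because they let us *guess* where a leaf belongs. Our fallback does sometimes run, and we prove that it runs rarely in every stretch of the text.

**Contributions.** All bounds are deterministic and worst-case, for a constant alphabet and $O(n)$ words of space.

- **Batches in linear time** (Theorem A). Any $m$ letters can be added to an explicit suffix tree in $O(m+\log^5 n)$ time. The previous bound was $O(m\log\log n)$.
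- **A real-time suffix tree** (Theorem B). Each letter takes $O(1)$ time, and so does each move in the current tree, starting from its root. A constant-time jump to one of the newest leaves is not supported (Section 5).
- **Real-time LZ77** (Theorem C). Each letter is assigned to its phrase in $O(1)$ time, before the next letter is read. The previous bound was $O(\log\log n)$ [17].

## 2 Background

This section fixes notation, recalls Weiner's algorithm, and lists the published results that we use.

**The problem.** At most $n$ letters $T[1],T[2],\dots$ arrive after a sentinel $T[0]$ that occurs nowhere else. Write $T(i..j]$ for $T[i+1..j]$ and $P_j$ for $T[0..j]$. A string *ends at* $j$ if it is a suffix of $P_j$. Let $\operatorname{lcs}(i,j)$ be the length of the longest common suffix of $P_i$ and $P_j$.

The tree $\mathcal T_t$ is the compacted trie of $P_0,\dots,P_t$, each read from right to left. It is the suffix tree of the reversed text. We identify a node $v$ with the substring of $T$ that it spells. So its ancestors are suffixes of it, its *depth* is $|v|$, and $\operatorname{lcs}(i,j)$ is the depth of the lowest common ancestor (lca) of leaves $i$ and $j$.

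The *locus* $\operatorname{loc}_t(S)$ is the highest node of $\mathcal T_t$ that has $S$ as a suffix, or nil if there is none. For nonempty $S$ it is the lca of the leaves at which $S$ ends. Every node stores one leaf $\operatorname{rep}(v)$ below it. A node that subdivides an edge inherits this leaf from the lower end of the edge.

**Weiner's step.** Let $S_t$ be the longest suffix of $P_t$ that also ends at some $j<t$. Call each such $j$ a *witness* of $t$, and put $\ell_t=|S_t|$, with $S_0$ empty. The *target* of step $t$ is $w_t=\operatorname{loc}_{t-1}(S_t)$. If $|w_t|>\ell_t$, the step subdivides the edge above $w_t$ to create the node $S_t$. It then hangs leaf $t$ below $S_t$.

If $\ell_t\ge1$, let $u_t$ be $S_t$ without its last letter. Then $u_t$ is a node, namely the lca of leaves $j-1$ and $t-1$ for any witness $j$. The *link* of a node $v$ for a letter $c$ is the locus of $vc$. The link of $u_t$ for $T[t]$ is thus the target.

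Since $\ell_t\le\ell_{t-1}+1$, the position $f_t=t-\ell_t$ never decreases. Call $\Delta_t=f_t-f_{t-1}$ the *drop* of step $t$. The node $u_t$ is at most $\Delta_t$ edges above $S_{t-1}$, and all drops sum to at most $n$.

**Why the worst case is hard.** Three questions need an answer.

1. *How wrong can an unrepaired link be?* One step can change the links of a whole path.
2. *How is $u_t$ found when many large drops come in a row?*
3. *How can a query see letters whose steps are still waiting?*

**Tools.** We use a word RAM with $\Theta(\log n)$-bit words, multiplication, division, shifts and $\lfloor\log_2\rfloor$. Constants that depend only on $n$ are precomputed. The following structures are deterministic, take linear space, and have worst-case bounds.

- A tree supports leaf insertion, edge subdivision and lca queries in $O(1)$ time [8].
- A sorted list supports insertion next to a given element in $O(1)$ time, and search in $O(\log n)$ steps and comparisons [7].
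- A dictionary on $O(\log n)$-bit keys supports insertion and lookup in $O((\log\log n)^2)$ time [3].

We also use the theorem of Fine and Wilf [11]: a string with periods $g,g'$ and length at least $g+g'$ has period $\gcd(g,g')$.

**Lemma 1.** *Let $g$ be the least period of $S$. If $S$ ends at $e$, let $R(e)$ be the length of the longest suffix of $P_e$ with period $g$.*

(a) *If $S$ ends at $e<e'$ and $e'-e\le|S|/2$, then $g$ divides $e'-e$, $R(e')=R(e)+e'-e$, and $S$ ends at $e'-g$.*

(b) *If $g\le|S|/2$, $S$ ends at $e$ and $e'$, and $R(e)<R(e')$, then $\operatorname{lcs}(e,e')=R(e)$.*

*Proof.* (a) The shift $e'-e$ is a period of $S$, so $g$ divides it by Fine and Wilf. The two occurrences overlap in at least $g$ letters, so their union has period $g$.

(b) Both prefixes end with the same $R(e)$ letters. Each of these letters repeats, so the sentinel is not among them. The preceding letter breaks the period in $P_e$ and follows it in $P_{e'}$. ∎

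## 3 The Algorithm

### 3.1 Overview

The *core* holds an explicit tree and receives letters in batches. It performs one step per letter (Figure 1), and it may read ahead within the batch. Sections 3.2 to 3.6 describe and analyse it. A *wrapper* feeds the core in the background and keeps the newest leaves in a small separate trie (Section 3.7). Table 1 lists the parameters.

```
step(t), with c = T[t]:
  try candidates until the guard accepts one as the target w_t:
    1. the root, then (if t > 1) leaf rep(w_{t-1}) + 1
    2. follow(lca(j-1, t-1), c) for each predicted witness j
    3. follow(v, c) for v = S_{t-1} and its next L ancestors
    4. the result of the fallback search
  insert leaf t, subdividing the edge above w_t if necessary
  advance the drain of stale links              (Section 3.3)
  compute cuts and process blocks that are due  (Section 3.5)
```
*Figure 1: A step of the core.*

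| Symbol | Meaning | Value |
|---|---|---|
| $K$ | depth up to which links are exact | $L^2$ |
| $q$ | length of a block | $L\lceil\log_2L\rceil$ |
| $r$ | least distance between cuts | least power of two $\ge qL^2$ |
| $\rho$ | context that determines a cut | $\Theta(r\log r)$ |
| $M$ | length of an epoch of the wrapper | $L^5$ |

*Table 1: Parameters, with $L=\max(8,\lceil\log_2n\rceil)$. Note that $\rho L=O(L^4\log^2L)=O(M)$.*

### 3.2 Guards and the fallback

Before leaf $t$ exists, $\operatorname{lcs}(j,t)$ can already be computed in constant time for $j<t$. It is $0$ if $T[j]\ne T[t]$, and $1+\operatorname{lcs}(j-1,t-1)$ otherwise.

**The guard.** For a candidate $w$, compute $h=\min(|w|,\operatorname{lcs}(\operatorname{rep}(w),t))$. Accept if both conditions hold:

- $w$ is the root, or its parent has depth less than $h$;
- $h<|w|$, or $w$ has no child for the letter $T[t-h]$.

These say that a search for $P_t$ from the root stops at $w$ or inside the edge above it. So the guard accepts exactly $w_t$, and then $h=\ell_t$.

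**The fallback.** We keep the Euler tour of the tree in a sorted list. A node $v$ has two entries, keyed by the reversal of $v$ and by that reversal followed by a letter $\infty$. A step adds at most four entries, and their neighbours are found in constant time because degrees are constant.

A search for the reversal of $P_t$ gives $\ell_t$, since a longest match is with an adjacent entry. The first entry not smaller than the reversal of $S_t$ then belongs to $w_t$. Each search takes $O(L)$ time. The second kind of search finds the locus of any suffix of $P_t$ that occurs in the tree.

The tree is therefore correct whatever candidates are tried. The rest of the analysis of the core concerns time.

### 3.3 Draining stale links

A subdivision puts a fresh node above an old one, and links to the old node remain usable: we climb from it until we reach the locus. The next lemma shows that this climb is short if the link is not too old.

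**Lemma 2.** *Let $S$ be a nonempty string that occurs in $P_{t'}$, and let $t'\le t\le t'+|S|/2$. In $\mathcal T_t$, the node $\operatorname{loc}_t(S)$ is at most three edges above $w=\operatorname{loc}_{t'}(S)$.*

*Proof.* Fix a leaf $j\le t'$ below $w$. Each proper ancestor of $w$ with depth at least $|S|$ was created at a step $e\in(t',t]$. The string $S$ ends at $e$, and the ancestor has depth $\operatorname{lcs}(j,e)$.

Suppose there are at least two such steps. By Lemma 1(a), $g\le|S|/2$ and their values $R(e)$ differ pairwise by at least $g$. So at most one step has $R(e)=R(j)$. A step with $R(e)>R(j)$ creates the ancestor of depth $R(j)$, so there is at most one of those.

A step with $R(e)<R(j)$ creates the ancestor of depth $R(e)$. If there were two, then $|w|$ and $R(j)$ would both exceed $|S|+g$. Choose $i\ge1$ with $|S|\le R(j)-ig<|S|+g$. Then $S$ ends at $j-ig$, and $\operatorname{lcs}(j-ig,j)=R(j)-ig$ by Lemma 1(b). So $w$ had a proper ancestor of depth at least $|S|$ already in $\mathcal T_{t'}$, a contradiction. ∎

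**Hints.** For each letter $c$, an internal node $v$ stores a *hint*: nil, or a present or former locus of $vc$. The hint of a leaf $j$ is computed when needed and is always exact. It is leaf $j+1$ if that leaf exists and $T[j+1]=c$, and nil otherwise. If the hint is not nil, $\mathrm{follow}(v,c)$ climbs from it while the parent has depth greater than $|v|$.

For any string $S$ that occurs, let $\operatorname{hint}(S,c)$ be the hint at its locus. Strings with the same locus end at the same positions, so they have the same exact link.

**Which links change.** Let $p_t$ be the lowest ancestor of leaf $t$ that belongs to $\mathcal T_{t-1}$, and put $\pi_t=|p_t|$ and $\pi_0=0$. Step $t$ changes the locus of $Sc$ exactly when $c=T[t]$ and $S$ is a suffix of $P_{t-1}$ with $|S|\ge\pi_t$.

We have $\pi_t\le\pi_{t-1}+1$. Indeed, if $p_t$ is not the root, it branches in $\mathcal T_{t-1}$. Removing its last letter gives a node of $\mathcal T_{t-2}$ that is a suffix of $P_{t-1}$.

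**The drain.** After inserting its leaf, step $t$ does the following.

1. It makes $\operatorname{hint}(S_{t-1},T[t])$ exact. The value is $S_t$ if $\ell_t=\ell_{t-1}+1$, and leaf $t$ otherwise.
2. If the node $S_t$ is new, it receives the hints of $w_t$, each non-nil one made exact by *follow*. The two nodes have the same exact links, because they end at the same positions before $t$. The new node also stores a pointer to $u_t$, the lca of leaves $\operatorname{rep}(w_t)-1$ and $t-1$.
3. For each $d$ with $\pi_t\le d\le\pi_{t-1}$ it releases a *task*: make $\operatorname{hint}(T[t-d..t-1],T[t])$ exact. The task has *length* $d$ and *position* $t-d$. The whole range is pushed on a stack as one record.
4. It runs pending tasks in order of decreasing position: all those at positions at least $t-K$, and then up to five more.

A suffix of $P_{t-1}$ longer than $\pi_{t-1}$ had locus $S_{t-1}$ or leaf $t-1$, so its hint for $T[t]$ is exact after items 1 and 2. Every other changed link gets a task.

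The positions released at step $t$ form the interval $(t-1-\pi_{t-1},\,t-\pi_t]$. These intervals are disjoint and increasing. Hence no position is used twice, and the top record always holds the next task.

**Lemma 3.** *After step $t$, every $\operatorname{hint}(S,c)$ equals $\operatorname{loc}_{t'}(Sc)$ for some $t'$ with $t-|S|/4\le t'\le t$, and it is exact if $|S|\le K$. Following a hint takes $O(1)$ time. The drain takes $O(m+K)$ time in any $m$ consecutive steps.*

*Proof.* Suppose a task of length $d$ from step $t$ is pending after step $t+e$. At least $5(e+1)$ tasks have run since its release, all at positions in $(t-d,t+e]$. So $5(e+1)\le d+e$, which gives $e+1\le d/4$. A task of length at most $K$ runs in the step that releases it.

The value $\operatorname{hint}(S,c)$ only ever changes to the exact link. If it is not exact, take the first step $t_1$ at which the link changed since the hint was last exact. The hint equals $\operatorname{loc}_{t_1-1}(Sc)$, and the task of length $|S|$ from step $t_1$ is pending. This proves the first claim. Lemma 2 then bounds the cost of *follow*, also in item 2, where the hint is one step older.

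A task from step $t$ with string $S$ runs by step $t+|S|/4$, and it needs two current loci. The node $\operatorname{loc}_t(S\,T[t])$ is $S_t$ if $|S|<\ell_t$, and leaf $t$ otherwise. By Lemma 2 the current locus is at most three edges higher.

For the locus of $S$ itself, the record keeps the node found by its previous task, of length $|S|-1$. If that node has depth $|S|-1$, we move to the appropriate child. Otherwise it was also the locus of $S$ when it was found, and Lemma 2 applies again. The first task of a record starts from the pointer stored at $p_t$, which leads to the node of depth $\pi_t-1$. If $\pi_t=0$, its locus is the root.

So a task takes constant time. In $m$ steps, the first part of item 4 ranges over at most $m+K$ positions. ∎

### 3.4 The cost of finding the target

A stale hint may still be nil. Call step $t$ *hidden* if $\ell_t\ge1$ and $\operatorname{hint}(u_t,T[t])$ is nil when the step begins. Call it an *exception* if it is hidden and line 1 of Figure 1 fails. A step has at most two predicted witnesses (Section 3.5).

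**Lemma 4.** *Finding $w_t$ always takes $O(L)$ time. If $t$ is not an exception, it takes $O(1+\Delta_t)$ time, and $O(1)$ time if one of its predictions is a witness. Any $K/4$ consecutive steps contain $O(L)$ exceptions.*

*Proof.* Line 1 succeeds if $\ell_t=0$, and at hidden steps that are not exceptions. At any other step that is not an exception, $\mathrm{follow}(u_t,T[t])=w_t$. A correct prediction gives $u_t$ in line 2. Line 3 reaches $u_t$ within $\Delta_t$ edges, unless $\Delta_t>L$, in which case the fallback costs $O(\Delta_t)$.

Now let $t$ be hidden. By Lemma 3, $\ell_t>K$ and every witness $j$ has $t-j\le\ell_t/4$. Lemma 1, applied to $S_t$, gives $\operatorname{lcs}(j,t)=R(t)-(t-j)$. So the witness is unique, and its leaf is the target.

Take exceptions $t<t'\le t+K/4$, with witnesses $t-\delta$ and $t'-\delta'$. Suppose that $T[e]=T[e-\delta]$ for all $e\in(t,t']$. Then $\ell$ grows by one at each of these steps, and $e-\delta$ is the only witness of $e$. Line 1 would succeed at $t'$. Hence $T[e]\ne T[e-\delta]$ for some $e\in(t,t']$.

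Let $V$ be the part of $S_{t'}$ that ends at $t$. It is a suffix of $S_t$, and $|V|\ge 3\ell_{t'}/4$. If $\delta\le\ell_{t'}/2$, then $V$ has periods $\delta$ and $\delta'$ with $\delta+\delta'\le|V|$. Their gcd is then a period of $V$, and so of $S_{t'}$, which has period $\delta'$. This contradicts the mismatch at $e$.

Therefore $\ell_{t'}<2\delta\le\ell_t/2$. The length halves from one exception to the next. ∎

### 3.5 Predicting witnesses

Large drops can only continue for long while the matches are long. We align long matches at common cuts, and then find the witnesses of $q$ consecutive steps with one search.

**Lemma 5.** *There is a set of positions, called cuts and including $0$, with these properties.*

(a) *If $\operatorname{lcs}(x,y)\ge\rho$, then both or neither of $x,y$ are cuts.*

(b) *Cuts are at least $r$ apart.*

(c) *If no cut lies strictly between $x$ and $t$, then $T(x..t-\rho]$ is shorter than $3r$ or has a period of at most $r$.*

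*The core knows by step $t$ whether $t$ is a cut, at a cost of $O(m+\rho)$ in any $m$ consecutive steps.*

This is a locally consistent parsing of a standard kind [5, 9, 14]. Appendix A proves the version stated here.

**Blocks and classes.** A cut $x$ *opens block $b\ge0$* at step $x+bq$ if there is no cut in $(x,x+bq]$. The block has *past* $T(x..x+bq]$ and *extension* $T(x+bq..x+(b+1)q]$. Blocks are processed in order of opening, each as soon as it is open and its extension has arrived.

The processed blocks with a given past form a *class*, and we name them by their cuts. A letter-by-letter trie of the pasts and extensions holds the classes. A cut keeps its place in this trie and advances $q$ letters per block. Counters in the trie let each class maintain a most frequent extension.

**Indexes.** An *index* for a class has a fixed *reference* string $F$ of length $q$. The *value* of a member is the length of the longest common prefix of its extension and $F$. Members $y$ are ordered as the leaves $y$ are ordered in the tree, so a comparison takes one lca query. A *query* for a cut $x$ returns, for every $i\in[1,q]$, the nearest member with value at least $i$ on each side of $x$.

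**Lemma 6.** *An index supports insertions and queries in $O(q)$ time.*

*Proof.* We adapt the maxima structure of Overmars and van Leeuwen [22]. The members are the leaves of an AVL tree. Each node lists those of its leaves whose value exceeds that of all its later leaves. The list has at most $q+1$ entries and is kept by value in a balanced tree with path copying.

A node's list is obtained from its children's lists by one split and one join, in $O(\log q)$ time. An insertion computes one value and $O(L)$ lists, in $O(q+L\log q)=O(q)$ time.

A query covers the members before $x$ by $O(L)$ subtrees and visits them from the nearest outwards. In each it reads, in increasing order, the entries whose value exceeds the best value $z$ so far. An entry of value $z'$ answers all $i\in(z,z']$. This takes $O(L\log q+q)$ time. The other side is symmetric. ∎

**Fresh indexes.** The best reference changes as a class grows, and changing it would change every value. We therefore fill a fresh index while the old one serves.

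A class with one member has a serving index whose reference is that member's extension. Whenever the size of the class becomes a power of two $s\ge1$, we start an empty index whose reference is a most frequent extension. Each of the next $s$ new members is inserted into the serving index, and also copies two members, in order of arrival, into the fresh one. At size $2s$ the fresh index is complete and takes over. So in a class of size $N$, the serving reference was chosen at a size greater than $N/4$.

**Processing a block.** Consider block $b$ of $x$. If its class is nonempty and its extension equals the serving reference, we query the serving index for $x$. Each member $y$ returned for $i$ gives the *prediction* $y+bq+i$ for step $x+bq+i$. If the class is nonempty and the extension differs from the reference, we call the block *bad*. In all cases $x$ then joins the class. The total time is $O(q)$.

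Step $t$ belongs to the last cut $x<t$ and to the block $b$ with $x+bq<t\le x+(b+1)q$. It uses only the predictions of that block. Call the step *covered* if $f_t\le x-\rho$.

**Lemma 7.** *A cut has $O(L)$ bad blocks. If the block of a covered step has been processed and is not bad, then one of the step's predictions is a witness.*

*Proof.* Let $N_b$ be the size of the class of block $b$ just before $x$ joins it. Every cut counted by $N_{b+1}$ is counted by $N_b$, and has the same extension there as $x$. So $N_{b+1}\le N_b$.

Let block $b$ be bad, with a reference chosen at size $s>N_b/4$. Among the first $s$ members, the extension of $x$ is at most as frequent as the reference. At least $s/2$ of them thus have an extension other than that of $x$. Hence $N_{b+1}<\frac78N_b$, which proves the first claim.

Let $t=x+bq+i$ be covered, let $j$ be a witness, and put $y=x-(t-j)$. Then $\operatorname{lcs}(y+e,x+e)\ge\rho$ for $0\le e\le t-x$. By Lemma 5(a), $y$ is a cut and opened block $b$. That block has the same past as the block of $x$, and the two extensions agree in their first $i$ letters. So the class is nonempty, the query was made, and $y$ has value at least $i$.

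Every member $y'$ with value at least $i$ satisfies $y'<x$ and
$$\operatorname{lcs}(y'+bq+i,\;t)=bq+i+\operatorname{lcs}(y',x).$$
Among these members, the last term is largest at a nearest one on one side of $x$. The prediction from that member is as good as $j$, so it is a witness. ∎

### 3.6 Why the budgets suffice

**Lemma 8.** *The core processes any batch of $m$ letters in $O(m+\rho L)$ time.*

*Proof.* Let the batch consist of steps $t_0+1,\dots,t_0+m$. The drain and the cuts take $O(m+\rho)$ time. The batch processes $O(m/q+1)$ blocks, at $O(q)$ each. By Lemma 4, the exceptions cost $O((m/K+1)L^2)=O(m+L^2)$. Only the last $q$ steps can belong to unprocessed blocks, and they cost $O(qL)$. It remains to bound the other searches for a target.

A *segment* is an interval $(x,x^+]$ from a cut to the next cut, or to the end of the batch if that comes first. The batch meets $O(m/r+1)$ segments. Call a segment *long* if its length exceeds $\rho L$, and *short* otherwise.

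*Covered steps.* Outside bad blocks they cost $O(1)$ each, by Lemmas 4 and 7. The bad blocks of one segment contain $O(qL)$ steps and cost $O(qL^2)=O(r)$. The total is $O(m+r)$.

*Uncovered steps in short segments.* Such a step has $f_t>t_0-\rho L-\rho$. The first one in the batch costs $O(L)$. Since $f$ never decreases and is at most $t_0+m$, all later drops in the batch sum to $O(m+\rho L)$.

*Uncovered steps in long segments.* The last $\rho$ steps of a long segment cost $O(\rho L)$. For an earlier step $t$, Lemma 5(c) gives $\ell_t\ge t-x-r$. If $t$ is uncovered, then $x-\rho<f_t\le x+r$. The first such step costs $O(L)$, and the drops of the others sum to at most $\rho+r$. The batch meets $O(m/(\rho L)+1)$ long segments, so the total is again $O(m+\rho L)$. ∎

### 3.7 The newest letters

**Two cores.** Epoch $e\ge0$ consists of the letters $eM+1,\dots,(e+1)M$. During it one core is *frozen* at $\mathcal T_{t_0}$, where $t_0=\max(0,(e-1)M)$. The other is advanced to $\mathcal T_{eM}$ during the first half of the epoch. That is a batch of at most $2M$ letters, so Lemma 8 allows constant work per arriving letter. The cores exchange roles when the next epoch starts. At every time $t$ we have $t_0\ge t-2M$.

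**Lemma 9.** *With $O(1)$ work per letter, $\operatorname{lcs}(i,j)$ is available in $O(1)$ time for all $i,j\le t$.*

*Proof.* Appendix B computes $\min(\operatorname{lcs}(i,j),2M)$ for $i\ne j$. If the result is $2M$, add $\operatorname{lcs}(i-2M,j-2M)$ from the frozen core. ∎

The newest leaves are few enough for packed words to replace links. The next lemma uses the incremental splitting of [10, 12].

**Lemma 10.** *A list of $O(M)$ elements with $O(1)$ colours supports the following in $O(1)$ time: insert next to a given element, colour an element, and find the nearest element of a given colour on a given side of an element.*

*Proof.* Let $\beta=\lceil\sqrt L\rceil$. The elements are the leaves of a tree of fixed height, with parent pointers. A node keeps its $O(\beta)$ children in slots. It packs the order of the slots, the free slots, and the colours present below each child into $O(1)$ words. Standard word operations insert or remove a child and find the next child containing a colour. A query walks up and down once, and a change updates the colours on the paths above it.

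When a node that is not part of a split reaches $8\beta$ children, it gets an empty right neighbour. Each of the next $\beta$ children added to either of the two nodes moves the last four children of the old node to the front of the new one. The order of the leaves is unaffected. Both nodes finish with between $4\beta$ and $5\beta$ children.

So a level receives at most one new node for every $3\beta$ additions to the level below. Since $M=\beta^{O(1)}$, a constant height ensures that the root never splits. ∎

**Windows.** At each multiple $a$ of $M$ we start a fresh *window*, which lives for $5M$ letters. At time $t$ it holds the compacted trie of the full prefixes $P_a,\dots,P_t$, read from right to left. There are $O(1)$ live windows, and the oldest has $a\le\max(0,t-4M)$.

A window has an lca structure and keeps its Euler tour in the list of Lemma 10. Leaf $j$ gets colour $T[j+1]$ when leaf $j+1$ is inserted.

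**Lemma 11.** *Let a window hold the leaves $a,\dots,t-1$, and let $c=T[t]$. Given the locus in this window of a suffix $S$ of $P_{t-1}$, we can find the locus of $Sc$, or nil, in $O(1)$ time. Leaf $t$ can be inserted in $O(1)$ time.*

*Proof.* For $a<j<t$, the string $Sc$ ends at $j$ exactly when leaf $j-1$ lies below the locus of $S$ and has colour $c$. The map $j-1\mapsto j$ preserves the order of these leaves, and Lemma 10 finds the first and last of them. Lemma 9 tells whether $Sc$ ends at $a$. The locus of $Sc$ is the lca of the at most three leaves so found.

Now consider the insertion. Within the window, $\operatorname{lcs}(j,t)$ is largest at $j=a$ or at a position $j$ such that $j-1$ is the nearest leaf of colour $c$ on one side of leaf $t-1$. Compare these candidates. If the maximum is $0$, the target is the root. If only $a$ attains it, the target is leaf $a$. Otherwise some $j>a$ attains it, and the first part, applied to the lca of $j-1$ and $t-1$, gives the target. ∎

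## 4 The Main Theorems

### 4.1 The explicit tree

**Theorem A.** *The tree $\mathcal T_t$ can be stored explicitly in $O(n)$ words so that appending any $m$ letters takes $O(m+\log^5n)$ deterministic worst-case time. This includes reporting $\ell_t$ and a witness for each new position $t$.*

*Proof.* The guard gives correctness, and Lemma 8 gives the time. The leaf $\operatorname{rep}(w_t)$ is a witness. A step allocates $O(1)$ words, and each of the $O(n/q)$ processed blocks allocates $O(q)$. The workspace for cuts is reused. ∎

With the schedule of Section 3.7, constant work per letter thus gives an explicit tree, and all values $\ell_t$, with a delay of $O(\log^5n)$ letters.

### 4.2 The current tree

A caller refers to nodes by *handles*, which are valid until the next letter arrives. It obtains them from $\mathit{root}()$, $\mathit{child}(v,c)$ and $\mathit{parent}(v)$. A handle also gives the depth of its node and a leaf below it, and hence the edge labels.

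**Theorem B.** *There is a deterministic structure of $O(n)$ words that takes each letter in $O(1)$ worst-case time. After letter $t$ it supports root, child and parent on $\mathcal T_t$, and lcs queries, in $O(1)$ worst-case time each.*

*Proof.* We maintain the two cores, the structure of Lemma 9 and the live windows. This takes constant time per letter and linear space. Every leaf of $\mathcal T_t$ lies in the frozen core or in the oldest live window.

The handle of a node $S$ holds $|S|$ and the loci $v_1,v_2$ of $S$ in these two tries. One of them may be nil. For $\mathit{child}(S,c)$ we first find the locus of $cS$ in each trie. If $|v_i|=|S|$, it is the child of $v_i$ for $c$. If $|v_i|>|S|$, it is $v_i$ or nil, according to the letter $T[\operatorname{rep}(v_i)-|S|]$.

If both results are nil, there is no such child. If exactly one is a node, the child has the depth of that node. If they are nodes $v_1',v_2'$, the child is the longest common suffix of all leaves below either. Its depth is
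$$\min\bigl(|v_1'|,\ |v_2'|,\ \operatorname{lcs}(\operatorname{rep}(v_1'),\operatorname{rep}(v_2'))\bigr).$$
In each case the loci of $cS$ are also the loci of the child. For *parent*, a handle points to the handle it was obtained from. ∎

Any algorithm that explores a suffix tree from its root can therefore run on the current text with constant slowdown.

### 4.3 Factorization without delay

The LZ77 factorization divides the text greedily into phrases. A phrase is a letter not seen before, or else the longest string starting there that also starts at an earlier position.

**Theorem C.** *The LZ77 factorization can be computed online, deterministically, in $O(n)$ words and $O(1)$ worst-case time per letter. After each letter the algorithm reports whether it extends the current phrase, and gives an earlier occurrence of the phrase if there is one.*

*Proof.* We keep a position $s$, and after letter $t$ we test whether $Q=T(s..t]$ ends at some $j<t$. If it does not, we *restart* with $s=t-1$ and test the single letter. If that fails too, we restart with $s=t$. The test consults three sources.

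*The windows.* Each live window keeps the locus of $Q$. Before leaf $t$ is inserted, Lemma 11 gives the locus of $Q$ among the earlier leaves, and so an occurrence if the window has one. After the insertion, the locus is the lca of that node and leaf $t$, or leaf $t$ if the result was nil. A restart returns to the root.

*The period.* We maintain the least period $g$ of $Q$ and test whether $\operatorname{lcs}(t-g,t)\ge|Q|$. Over a constant alphabet, the string-matching automaton of $Q$ [15] gives $g$ in constant time per letter, since each new state copies the transitions of its longest border.

*The frozen core.* A *walker* holds $\operatorname{loc}_{t_0}(Q)$ and advances by *follow*. If it meets a nil hint, it stays nil until the next restart. When a core reaches $\mathcal T_{t_0}$, its walker is placed by a fallback search at the locus of the string $Q$ of time $t_0$. In the second half of that epoch it replays the letters and restarts since $t_0$, a constant number per letter. It is thus up to date when the core is frozen.

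Each source reports only true earlier occurrences. Conversely, let $Q$ end at $t-\delta$ with $\delta\ge1$. If $\delta\le4M$, the oldest window finds an occurrence. If $\delta\le|Q|/2$, the period test succeeds by Lemma 1(a). Otherwise $\delta>2M+|Q|/4$, so every prefix of $Q$ ends somewhere before $t_0-|Q|/4$. By Lemma 3 the walker has met no nil hint, and a leaf below it gives an occurrence. ∎

## 5 Limitations

**Access to the newest leaves.** The strictest reading of real-time construction asks for a single explicit tree in which leaf $t$ is attached before letter $t+1$ arrives. We do not achieve that. Theorem A gives an explicit tree with a delay, and Theorem B gives the current tree from its root. Neither finds the parent of leaf $t$, or $\ell_t$, in constant time as soon as letter $t$ arrives. The interface of Theorem B does not include suffix links.

**The alphabet.** A new node copies one hint per letter of the alphabet, so our bounds need a constant alphabet.

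**Constants.** We have not optimized the exponent in $\log^5n$. The hidden constants are large, especially in Appendix B, and we make no claim about practical speed.

## 6 Related Work

The closest construction is that of Breslauer and Italiano [6]. They already postpone link repairs and perform them from shallow nodes to deep ones, and Section 3.3 follows that order. They find $u_t$ by a marked-ancestor query at every step, which costs $O(\log\log n)$. Our guarded predictions replace that query. Kopelowitz [16] and Fischer and Gawrychowski [13] treat large alphabets. Köppl and Kucherov [17] derive online algorithms for LZ77 and the values $\ell_t$ from these constructions.

Real-time *indexing* asks only for pattern searches. Slisenko [24], Kosaraju [18] and Amir and Nor [2] decide whether a pattern occurs. Kucherov and Nekrich report all occurrences for constant alphabets [19], and have recently given a real-time index for integer alphabets [20]. Treating the latest letters separately from a delayed structure appears in [19]. So does the implementation of Weiner's step by a coloured Euler tour, which our windows adapt.

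From Firsov [12] we take the combination of guards, fresh units and repairs paid for by growth. Its splitting technique is due to Dietz and Sleator [10], and background rebuilding to Overmars [21]. The bound on bad blocks is a heavy-path argument [23]. The parts we believe to be new are the block predictor, the bounds on stale and missing hints in Lemmas 2 and 4, and the three theorems.

## 7 Conclusion

The amortization in Weiner's algorithm can be confined to stretches of polylogarithmic length, and such a stretch is small enough to handle with packed words. This gives constant worst-case time per letter for a suffix tree explored from its root, and for LZ77. Natural next steps are to shorten the delay of the explicit tree and to allow larger alphabets.

## AI Disclosure

This paper was written by the language model Claude (Anthropic). The proofs have not been machine-checked, and the algorithm has not been implemented.

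## A Choosing the Cuts

This appendix proves Lemma 5, using deterministic coin tossing [9].

**Marks.** Mark each position $y\ge3r$ such that $T(y-3r..y]$ has no period of at most $r$. Then thin the marks in rounds $i=0,\dots,\log_2r-1$. Round $i$ joins consecutive marks at distance less than $2^{i+1}$, and keeps a maximal independent set of the resulting paths.

By induction, marks are at least $2^{i+1}$ apart after round $i$. A mark removed in that round is less than $2^{i+1}$ from one that is kept. So the final marks are at least $r$ apart, and each initial mark is less than $2r$ from a final one.

**The independent set.** If $y$ is joined to a mark $y^-$ on its left, let $h=\operatorname{lcs}(y^-,y)$. Otherwise let $h=0$. We have $h<3r$, since otherwise $y-y^-<r$ would be a period of $T(y-3r..y]$. Give $y$ the colour $(h,T[y-h])$. Joined marks have different colours, because $T[y^--h]\ne T[y-h]$.

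These colours have $O(\log r)$ bits. Recolour $y$ by the lowest bit index at which its colour differs from that of $y^-$, together with its own bit there. Use index $0$ if there is no $y^-$. Joined marks again differ, and now there are $O(\log r)$ colours. Go through the colours in order, and keep each mark that is not joined to a mark already kept.

**Locality.** A decision in round $i$ depends on the marks within distance $O(2^i\log r)$ and on the $3r$ letters ending at each. So there is $\rho_0=\Theta(r\log r)$, with $\rho_0\ge3r$, such that the final status of $y$ depends only on letters at distance less than $\rho_0$. The cuts are $0$ and the positions $y+2\rho_0$ for final marks $y$. Put $\rho=3\rho_0$. Properties (a) and (b) follow.

For (c), an initial mark in $[x+3r,t-\rho]$ would give a cut strictly between $x$ and $t$. So every substring of length $3r$ in $T(x..t-\rho]$ has least period at most $r$. Consecutive ones overlap in $3r-1$ letters and have the same least period by Fine and Wilf. That period extends to the whole string.

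**Time.** After each step $t$ divisible by $\rho_0$, run the rule on the last $3\rho_0$ letters. This determines the cuts in $(t,t+\rho_0]$.

To find the initial marks, compute the least period of each substring of length $2r$ that starts at a multiple of $r$, in $O(r)$ time [15]. If it is at most $r$, extend it as far as it holds, by up to $r$ letters each way. Every substring of length $3r$ contains such an aligned substring. It has a period of at most $r$ exactly when it lies within the extension.

Round $i$ has $O(\rho_0/2^i)$ marks. Its lcs values come from the tree, and a bucket sort orders its colours. The total time is $O(\rho_0)$. ∎

## B Short Comparisons Without Delay

This appendix computes $\min(\operatorname{lcs}(i,j),2M)$ for $i\ne j$ in constant time, with constant work per letter. It nests a constant number of difference covers, a known tool for such queries [4].

**Samples.** Let $p=\lceil L^{1/8}\rceil$ and $h_k=p^{2k}$. Then $h_4=\Theta(L)$ and $h_{21}\ge2M$. Let
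$$D=\{0,1,\dots,p-1\}\cup\{p,2p,\dots,(p-1)p\}.$$
Every residue modulo $p^2$ is a difference of two elements of $D$, found by rounding it up to a multiple of $p$. A position is a *$k$-sample* if its $k$ lowest digits in base $p^2$ lie in $D$.

For any $i,j$ and constant $k$, we can find in constant time a shift $\delta\in[2h_k,3h_k)$ that makes both $i-\delta$ and $j-\delta$ $k$-samples. We fix the digits one at a time, starting from the lowest, and then add $2h_k$.

**Tries.** For $4\le k\le20$, trie $k$ stores one sequence of $p^2$ *names* for every $k$-sample $y$. They name the pieces of length $h_k$ that end at $y,\ y-h_k,\ y-2h_k,\dots$, with the text padded by blanks on the left.

For $k=4$, the name is the piece itself, packed into $O(1)$ words. For $k>4$, the piece ends at a $(k-1)$-sample, and its name is the leaf of that sample in trie $k-1$. A piece that ends at a negative position gets a dummy name. Names are equal exactly when the pieces are equal.

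Children are found through a dictionary, and each trie supports lca queries. An aligned group of $h_4$ positions contains at most $(2p)^4$ samples. Each costs $O(p^2(\log\log n)^2)$ time over all tries, so the group costs $O(h_4)$. We spread this work over the next $h_4$ letters. At time $t$, all samples up to $t-2h_4$ are therefore present.

**Queries.** Let $C_k(i,j)=\min(\operatorname{lcs}(i,j),h_k)$. Word operations on the packed text give $C_4$.

To compute $C_{k+1}(i,j)$, take the shift $\delta$ above and compare the last $\delta$ letters with at most three calls to $C_k$. If they agree, both $i-\delta$ and $j-\delta$ are present in trie $k$. Their lca gives the number of equal pieces, and one more call to $C_k$ examines the first unequal piece, if there is one. The result is capped at $h_{k+1}$. The recursion has constant depth, so $C_{21}$ takes constant time. ∎
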